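\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\ghat}{\widehat{\mathfrak{g}}}
\newcommand{\sw}{\mathfrak{sl}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\pone}{\mathbb{P}^1}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sC}{\mathsf{C}}
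\newcommand{\sE}{\mathsf{E}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\hole}{\rho^{\mathrm{h}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[String hypothesis and thermodynamic Bethe Ansatz]
{The string hypothesis and the thermodynamic Bethe Ansatz for quantum affine algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The generalized Baxter relations encode the spectrum of the XXZ-type model of a quantum affine algebra $U_q(\ghat)$ in the roots of the Baxter polynomials. The string hypothesis and the thermodynamic Bethe Ansatz predict the behavior of these roots, and of the free energy, as the length of the chain tends to infinity. We prove these predictions for every simple Lie algebra $\g$, every Kirillov--Reshetikhin module, and $0<q<1$. At every temperature, the free energy is given by the unique solution of the thermodynamic Bethe Ansatz equations. In a regular magnetic field, the distribution of the roots of an eigenvector drawn from the Gibbs measure converges almost surely to the predicted distribution of strings. The proofs combine the $T$-system with the unitarity of Kirillov--Reshetikhin modules, which we establish in all types. Letting $q\to1$, we obtain the free energy of the isotropic Heisenberg and Sutherland chains at all temperatures.
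\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a complex simple Lie algebra $\g$, with simple roots $\al_i$, $i\in I$, and a real number $q=e^{-\hbar}$ between $0$ and $1$. Every Kirillov--Reshetikhin (KR) module $V$ over the quantum affine algebra $U_q(\ghat)$ defines an integrable spin chain with space of states $V^{\otimes L}$. This paper describes its spectrum in the limit $L\to\infty$. We first recall the problem and then state the results.

\medskip

(1) For $\g=\sw_2$ and $V=\C^2$ the model is the XXZ chain with anisotropy $\cosh\hbar$. The eigenvalues of its transfer-matrix on the states with $n$ reversed spins satisfy Baxter's relation
$$
t(z)=q^{n}\frac{Q(zq^{-1})}{Q(zq)}+\Bigl(\frac{q-qz}{1-q^2z}\Bigr)^{L}q^{-n}\frac{Q(zq^{3})}{Q(zq)},
$$
where $Q$ is a polynomial of degree at most $n$. Frenkel and Hernandez \cite{FH1} proved the analogue for arbitrary $\g$, conjectured in \cite{FR}. It involves one \emph{Baxter polynomial} $Q_i$ for each $i\in I$. They went on to obtain the $QQ$-system \cite{FH2} and to formulate extensions of both systems indexed by the Weyl group \cite{FH3}; see \cite{HN,KLLPW} for recent progress on the latter.

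These relations hold for each $L$ separately, and the number of eigenvalues they describe grows exponentially with $L$. To draw physical conclusions from them, one has to answer two questions. Where do the roots of the $Q_i$ lie when $L$ is large? And what is the sum of the Boltzmann weights of all the eigenvectors?

\medskip

(2) The expected answer to the first question is the \emph{string hypothesis}, which goes back to Bethe \cite{Be}. Write $(\al_i,\al_i)=2d_i$, $q_i=q^{d_i}$, and $\sS_m=\{m-1,m-3,\dots,1-m\}$. According to this hypothesis, the roots of $Q_i$ arrange themselves in strings $\{yq_i^{s}\}_{s\in \sS_m}$ with centers $y$ on the unit circle $\T$.

We label the types of strings by $\nu=(i,m)\in I\times\Z_{\geq1}$ and set $\ell_\nu=d_im$. The same set labels the KR modules. Let $o=(i_0,m_0)$ be the label of $V$ and $\la_V=m_0\omega_{i_0}$ its highest weight. For $\nu=(i,m)$ and $\mu=(j,n)$, define distributions $G_{\nu\mu}$, $K_{\nu\mu}$ on $\T$ by their Fourier coefficients
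\begin{equation}\label{kernels}
\wh G_{\nu\mu}(k)=\frac{\delta_{ij}\,g_{\nu\mu}}{\sinh(d_ix)},\qquad
\wh K_{\nu\mu}(k)=\frac{\sinh((\al_i,\al_j)x)\,g_{\nu\mu}}{\sinh(d_ix)\sinh(d_jx)},\qquad x=\hbar|k|,
\end{equation}
where $g_{\nu\mu}=\sinh(\min(\ell_\nu,\ell_\mu)x)\,e^{-\max(\ell_\nu,\ell_\mu)x}$. Values at $x=0$ are understood as limits. Integrals and convolutions on $\T$ use the Haar probability measure.

A \emph{string density} is a family $\rho=(\rho_\nu)$ of non-negative functions on $\T$ with $\sum_\nu\int\rho_\nu<\infty$ such that the \emph{hole densities}
\begin{equation}\label{BT}
\hole_\nu:=G_{\nu o}-\sum_\mu K_{\nu\mu}*\rho_\mu
\end{equation}
are non-negative. We put $\sigma_\nu=\rho_\nu+\hole_\nu$ and define the entropy and the weight of $\rho$ by
$$
S(\rho)=\sum_\nu\int\bigl(\sigma_\nu\log\sigma_\nu-\rho_\nu\log\rho_\nu-\hole_\nu\log\hole_\nu\bigr),\qquad
\la(\rho)=\la_V-\sum_{i,m}m\al_i\int\rho_{i,m}.
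$$

\medskip

(3) The expected answer to the second question is the \emph{thermodynamic Bethe Ansatz} (TBA). It was invented by Yang and Yang \cite{YY2} for the Bose gas. Takahashi \cite{Tak} and Gaudin \cite{Ga} adapted it to the Heisenberg and XXZ chains, assuming the string hypothesis; for other $\g$, see \cite{BR,KNS}.

Let $H$ be a local Hamiltonian of the chain, that is, a Hermitian combination of finitely many logarithmic derivatives of the transfer-matrix. It assigns an energy $\ep_\nu(y)$ to a string of type $\nu$ centered at $y$ (see Section \ref{chain}). The main example is $H=\beta I_1$, where $I_1$ is the nearest-neighbor Hamiltonian and $\beta\in\R$. Then $\ep_\nu=\beta G_{o\nu}$, and the two signs of $\beta$ give the ferromagnet and the antiferromagnet. Let $h$, the magnetic field, be a real element of the Cartan subalgebra of $\g$. It is \emph{dominant} if all $\al_i(h)\geq0$, and \emph{regular dominant} if all $\al_i(h)>0$. The TBA equations are
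\begin{equation}\label{TBA}
\log(1+\eta_\nu)=\ep_\nu+m\al_i(h)+\sum_\mu K_{\nu\mu}*\log(1+\eta_\mu^{-1}),\qquad \nu=(i,m).
\end{equation}
By a solution we mean a family of positive continuous functions $\eta_\nu$ on $\T$ satisfying \eqref{TBA} and $\sum_\nu\int\log(1+\eta_\nu^{-1})<\infty$.

\medskip

(4) We prove that both answers are correct.

\begin{thm}\label{main1}
Let $H$ be a local Hamiltonian and let $h$ be dominant. The system \eqref{TBA} has a unique solution, and there is a unique string density $\rho^*$ whose hole densities are $\eta_\nu\rho^*_\nu$. We have
\begin{align*}
\lim_{L\to\infty}\frac1L\log\Tr_{V^{\otimes L}}e^{-H+h}
&=\la_V(h)+\sum_\nu\int G_{o\nu}\log(1+\eta_\nu^{-1})\\
&=\max_\rho\Bigl(S(\rho)-\sum_\nu\int\ep_\nu\rho_\nu+\la(\rho)(h)\Bigr),
\end{align*}
and the maximum over all string densities is attained only at $\rho^*$.
\end{thm}

The transfer-matrices have an orthonormal basis of joint eigenvectors which are weight vectors (Corollary \ref{normal}). The \emph{Gibbs measure} gives each basis vector a probability proportional to the eigenvalue of $e^{-H+h}$ on it.

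\begin{thm}\label{main2}
Let $h$ be regular dominant. For each $L$, draw a joint eigenvector from the Gibbs measure, and let $Q_i$, $i\in I$, be Baxter polynomials for it. Then almost surely, for all $i\in I$ and all continuous functions $\phi$ on $\pone$,
$$
\lim_{L\to\infty}\frac1L\sum_{Q_i(w)=0}\phi(w)=\sum_{m\geq1}\ \sum_{s\in\sS_m}\int_\T\phi(yq_i^s)\,\rho^*_{i,m}(y)\,dy .
$$
\end{thm}

For every dominant $h$, including $h=0$, we also find the asymptotics of the eigenvalues of all KR transfer-matrices (Theorem \ref{eigen}).

\medskip

(5) To our knowledge, these theorems are new already for the XXZ chain. The Yang--Yang formula for the repulsive Bose gas, where there are no strings, was proved by Dorlas, Lewis and Pul\'e \cite{DLP}. For the XXZ chain, the real roots of the ground state and of low-lying states are treated in \cite{YY1,Ko,DKKMT}. The closest rigorous result at positive temperature that we know is that of G\"ohmann, Goomanee, Kozlowski and Suzuki \cite{GGKS}. They expressed the XXZ free energy through a non-linear integral equation when the temperature is high enough.

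\medskip

(6) We never solve the Bethe Ansatz equations. We first show that KR modules are unitary, by the argument on ends of complementary series that Tadi\'c used for Speh representations \cite{Tad}. Unitarity makes the quantum transfer-matrices \cite{Sz} completely positive maps, so they have a joint Perron--Frobenius eigenvalue.

It has long been known \cite{Kl,KSS,KNS} that the TBA equations follow from the $T$-system, provided that this eigenvalue has no zeros in certain domains. This property has been assumed on numerical evidence. We derive it from positivity and the argument principle, which gives Theorem \ref{main1}.

For Theorem \ref{main2} we regard the logarithms of the moduli of the eigenvalues as subharmonic functions. Unitarity shows that one of them becomes harmonic near $\T$ in the limit, and the $T$-system passes this property on to all the others. The resulting link between transfer-matrices and string densities was proposed for $\sw_2$, under the string hypothesis, in \cite{IQDB}. The generalized Baxter relations then locate the roots.

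\begin{rem}
Theorem \ref{main2} concerns the limiting distribution of the roots. Individual roots may violate the string hypothesis \cite{EKS}. We do not treat $q\neq1$ on the unit circle, or the roots of the $Q_i$ for non-regular $h$.
\end{rem}

Section \ref{back} collects known results. Section \ref{unit} is devoted to unitarity, and Section \ref{tba} to the equations \eqref{BT} and \eqref{TBA}. Theorems \ref{main1} and \ref{main2} are proved in Sections \ref{qtm} and \ref{roots}. In Section \ref{examples} we compute ground state energies and pass to the isotropic limit.

\section{Background on quantum affine algebras}\label{back}

This section fixes notation and states the results that we quote. General references are \cite{CP,FR,FH1}.

\subsection{Kirillov--Reshetikhin modules and the $T$-system}

We normalize the invariant form by $\min d_i=1$ and put $d=\max d_i$. The algebra $U_q(\ghat)$ has level $0$ and coproduct
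$$
\Delta(e_i)=e_i\otimes1+k_i\otimes e_i,\qquad \Delta(f_i)=f_i\otimes k_i^{-1}+1\otimes f_i,\qquad \Delta(k_i)=k_i\otimes k_i.
$$
All modules are finite-dimensional and of type $1$. Their Grothendieck ring is commutative. We write $M(z)$ for the shift of $M$ by the spectral parameter $z$, and $L(\sm)$ for the simple module whose highest monomial in the variables $Y_{i,z}$ is $\sm$. The other monomials of the $q$-character $\chi_q(L(\sm))$ are products of $\sm$ and inverses of the monomials
$$
A_{i,z}=Y_{i,zq_i}Y_{i,zq_i^{-1}}\prod_{j\neq i}\ \prod_{s\in\sS_{-(\al_i,\al_j)/d_j}}Y_{j,zq^s}^{-1}.
$$

For $\nu=(i,m)$ we set $d_\nu=d_i$, $q_\nu=q_i$, $\nu^\pm=(i,m\pm1)$, and
$$
W_\nu(z)=L\Bigl(\prod_{s\in\sS_m}Y_{i,zq_i^s}\Bigr),\qquad W_\nu=W_\nu(1),\qquad \A_\nu=\{q_\nu<|z|<q_\nu^{-1}\}.
$$
Thus $V=W_o$. The module $W_{i,0}$ is trivial, and all terms labeled by $(i,0)$ are to be omitted.

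Let $\cN(\nu)$ be the following multiset of pairs $(\mu,s)$. A neighbor $j$ of $i$ with $d_j\leq d_i$ contributes $((j,md_i/d_j),0)$. For a neighbor with $d_j>d_i$, write $m=dn+r$ with $0\le r<d$. Then $j$ contributes $((j,n+1),s)$ for $s\in\sS_r$ and $((j,n),s)$ for $s\in\sS_{d-r}$. The multiset $\cN(\nu)$ is stable under $s\mapsto-s$, and each of its elements satisfies $s=0$ or $|s|\leq d_\mu-d_\nu$. Any label can be reached from any other by steps $\nu\to\nu^\pm$ and $\nu\to\mu$, $(\mu,s)\in\cN(\nu)$.

\begin{thm}\label{known}
(1) \cite{N1,H} The Grothendieck ring contains the relations ($T$-system)
$$
[W_\nu(zq_\nu)][W_\nu(zq_\nu^{-1})]=[W_{\nu^-}(z)][W_{\nu^+}(z)]+\prod_{(\mu,s)\in\cN(\nu)}[W_\mu(zq^s)].
$$
The highest monomial of the last term is that of the other two times $\prod_{s\in\sS_m}A^{-1}_{i,zq_i^s}$.

(2) \cite{H} Every non-highest monomial of $\chi_q(W_\nu(z))$ contains a negative power of some $Y_{j,zq^s}$ with $s\geq\ell_\nu+d_\nu$.

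(3) \cite[Section 6]{FM} Every non-highest monomial of $\chi_q(W_{i,1}(z))$ is the product of $Y_{i,z}A_{i,zq_i}^{-1}$ and factors $A^{-1}_{j,zq^s}$ with $s\geq1$. It involves only variables $Y_{j,zq^s}$ with $s\geq1$. The substitution $Y_{j,zq^s}\mapsto Y_{j,zq^{-s}}^{-1}$ turns $\chi_q(W_{i,1}(z))$ into the $q$-character of the dual module with lowest monomial $Y_{i,z}^{-1}$.
\end{thm}

We also use the fact that $\dim W_{i,m}$ grows at most polynomially in $m$. Indeed, the relations of \cite{C1} show that the classical limit of $W_{i,m}$ is cyclic over $\mathfrak n^-\otimes\C[t^{\pm1}]/(t-1)^N$, with $N$ independent of $m$. Its weights have depth $O(m)$, so the Poincar\'e--Birkhoff--Witt theorem gives the bound.

\subsection{$R$-matrices}\label{Rmat}

The universal $R$-matrix defines invertible series $\cR_{M,N}(z)\in\End(M\otimes N)[[z]]$. They are natural in $M$ and $N$ and satisfy
\begin{equation}\label{quasi}
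\cR_{M\otimes M',N}=\cR_{M,N}\cR_{M',N},\qquad \cR_{M,N\otimes N'}=\cR_{M,N'}\cR_{M,N}.
\end{equation}
Let $M=L(\sm)$ and $N=L(\sm')$. Then $\cR_{M,N}(z)=\langle\sm,\sm'\rangle(z)\,R_{M,N}(z)$, where $R_{M,N}(z)$ is rational and fixes the product of the highest weight vectors. If $P$ is the flip, then $\check R_{M,N}(z)=PR_{M,N}(z)$ is a homomorphism $M(z)\otimes N\to N\otimes M(z)$. The scalar factor is multiplicative in each argument, and
\begin{equation}\label{pairing}
\langle A_{i,a}^{-1},Y_{j,c}\rangle(z)=\langle Y_{j,a},A_{i,c}^{-1}\rangle(z)=b_{d_i}(za/c)^{\delta_{ij}},\qquad b_r(z):=\frac{q^r-z}{1-q^rz};
\end{equation}
see \cite[Sections 4 and 6]{FR}. We abbreviate $R_{W_\nu,W_\mu}$ to $R_{\nu\mu}$.

For $\nu=(i,m)$ and $\mu=(j,n)$, put $B_{\nu\mu}=1$ if $i\neq j$. If $i=j$, put
$$
B_{\nu\mu}(z)=\prod_{s\in\sS_m,\,s'\in\sS_n}b_{d_i}(zq_i^{s+s'})=\prod_{l=1}^{\min(m,n)}b_{d_i(|m-n|+2l-1)}(z).
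$$
This function has modulus $1$ on $\T$ and has no zeros or poles in $\A_\nu$. On $\T$, the function $zb_r'/b_r$ is the Poisson kernel with Fourier coefficients $q^{r|k|}$. Hence $zB'_{\nu\mu}/B_{\nu\mu}=G_{\nu\mu}$ on $\T$.

\subsection{Transfer-matrices and Baxter polynomials}\label{chain}

Let
$$
\bt_\nu(z)=\Tr_{W_\nu}\bigl(R^{(1)}_{\nu o}(z)\cdots R^{(L)}_{\nu o}(z)\bigr)\in\End V^{\otimes L},
$$
where the superscript indicates a factor of $V^{\otimes L}$. These operators commute and preserve weights. By Theorem \ref{known},(1) and \eqref{pairing}, their joint eigenvalues $t_\nu(z)$ satisfy
\begin{equation}\label{Tt}
t_\nu(zq_\nu)\,t_\nu(zq_\nu^{-1})=t_{\nu^-}(z)\,t_{\nu^+}(z)+B_{\nu o}(z)^L\prod_{(\mu,s)\in\cN(\nu)}t_\mu(zq^s).
\end{equation}

The module $V\otimes V$ is simple (Proposition \ref{poles}). So $R_{oo}(1)=P$, and $\bt_o(1)$ is the cyclic shift. For $L>k$, the operator
$$
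I_k=(z\partial_z)^k\log\bigl(\bt_o(1)^{-1}\bt_o(z)\bigr)\big|_{z=1}
$$
is the sum of the translates of a fixed operator acting on $k+1$ consecutive factors \cite{Lu}. In particular, $I_1$ is the sum of the translates of $\check R_{oo}'(1)$.

\begin{defi}
A \emph{local Hamiltonian} $H$ is the Hermitian part of a finite sum $\sum_{k\geq1}c_kI_k$, where the $c_k\in\C$ do not depend on $L$. For $u=\re\phi$ with $\phi$ holomorphic near $1$, we set $\partial_Hu=\re\sum_kc_k(z\partial_z)^k\phi(1)$. The \emph{string energies} of $H$ are
$$
\ep_\nu(y)=\partial_H\log|B_{o\nu}(\,\cdot\,/y)|,\qquad y\in\T.
$$
\end{defi}

Consider a joint eigenvector of weight $L\la_V-\sum_jn_j\al_j$. We regard a non-zero polynomial $Q_j$ of degree at most $n_j$ as having $n_j$ roots in $\pone$, and put
$$
\sy_j(z)=q_j^{n_j}\frac{Q_j(zq_j^{-1})}{Q_j(zq_j)}=\prod_{Q_j(w)=0}b_{d_j}(z/w).
$$
For a monomial $\sm=Y_{i,z}\prod A_{j,c}^{-1}$, let $\varphi_\sm=\prod B_{(j,1),o}(c)$, and let $\sm(\sy)$ be the result of replacing each $Y_{j,c}$ in $\sm$ by $\sy_j(c)$.

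\begin{thm}\cite[Theorem 5.11]{FH1}\label{baxter}
For every joint eigenvector there are non-zero polynomials $Q_j$ of degree at most $n_j$ such that, for all $i\in I$,
\begin{equation}\label{TQ}
t_{i,1}(z)=\sum_\sm\varphi_\sm^L\,\sm(\sy).
\end{equation}
The sum runs over the monomials of $\chi_q(W_{i,1}(z))$, counted with multiplicity.
\end{thm}

We call any such tuple \emph{Baxter polynomials} for the eigenvector. In \cite{FH1} the trace is twisted by a generic element of the torus. Every joint eigenvalue without twist is a limit of joint eigenvalues with generic twist, so the statement above follows by taking limits of the $Q_j$ in projective space.

\section{Unitarity}\label{unit}

We prove in Theorem \ref{unitary} that all KR modules are unitary. Three consequences are drawn in Section \ref{conseq}.

\subsection{Hermitian duals}

Let $*$ be the antilinear anti-involution of $U_q(\ghat)$ with $k_i^*=k_i$ and $e_i^*=q_ik_if_i$ for $i\in I\cup\{0\}$. It commutes with $\Delta$. A module is \emph{unitary} if it has an inner product for which $a^*$ is the adjoint of $a$ for all $a$. The antilinear functionals on a module $M$ form a module $M^\dagger$, with $(a\phi)(v)=\phi(a^*v)$. The functor $\dagger$ is exact and contravariant, and it preserves weights. It satisfies $(M\otimes N)^\dagger=M^\dagger\otimes N^\dagger$ and $M(z)^\dagger=M^\dagger(1/\bar z)$.

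\begin{lem}\label{fund}
After all spectral parameters are multiplied by a fixed positive number, we have $L(\prod Y_{i,z})^\dagger\simeq L(\prod Y_{i,1/\bar z})$, and the modules $W_{i,1}$ are unitary.
\end{lem}

\begin{proof}
Over $\mathbb Q(q)$, the $i$th fundamental module of \cite{Ka} has a global basis. It also has a symmetric bilinear form for which this basis is orthonormal at $q=0$ and $e_i$ is adjoint to $q_i^{-1}k_i^{-1}f_i$ \cite{N2}. Multiplying the form by $q^{(\gamma,\gamma)}$ on the subspace of weight $\gamma$ makes it $*$-invariant. The dimension of a fundamental module does not depend on $q$ \cite{FM}, so the specialization at each $q\in(0,1)$ is simple. Hence the form, normalized on the highest weight vector, has neither a pole nor a radical there. It is positive definite for small $q$, and therefore for all $q\in(0,1)$. Thus, for each $i$, some $L(Y_{i,z})$ is unitary.

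We have $L(Y_{i,z})^\dagger\simeq L(Y_{i,c_i/\bar z})$ for some constants $c_i$. The same rule holds for all highest monomials, since they are multiplicative. Applying $\dagger$ to the $T$-system with $m=1$ gives $c_i=c_j$ for neighbors $i,j$. A unitary $L(Y_{i,z})$ has $|z|^2=c_i$. So the common value is positive and can be scaled to $1$. Finally, shifts by elements of $\T$ preserve unitarity.
\end{proof}

\subsection{Poles of $R$-matrices}

The next statement is a form of Chari's cyclicity criterion \cite{C2}. We include a proof in our conventions.

\begin{prop}\label{poles}
Let $\delta=|\ell_\nu-\ell_\mu|+d_\nu+d_\mu$. The module $W_\nu(z)\otimes W_\mu$ is simple for $q^\delta<|z|<q^{-\delta}$, and $R_{\nu\mu}(z)$ is regular for $|z|<q^{-\delta}$.
\end{prop}

\begin{proof}
Modulo terms which strictly raise the weight of the second factor, the Drinfeld generators satisfy $\Delta(\phi_i^\pm(u))\equiv\phi_i^\pm(u)\otimes\phi_i^\pm(u)$ \cite{Da}. Taking commutators with $\Delta(e_i)$ gives $\Delta(x_{i,r}^+)\equiv x^+_{i,r}\otimes1$.

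Take the highest weight vector of a simple submodule of $W_\nu(z)\otimes W_\mu$, and a non-zero component of it whose weight in $W_\mu$ is minimal. This component is killed by all $x^+_{i,r}\otimes1$, so its first factor is the highest weight vector. Hence the highest monomial of the submodule is that of $W_\nu(z)$ times a monomial of $\chi_q(W_\mu)$. Write $|z|=q^t$ and $\delta'=\ell_\mu-\ell_\nu+d_\nu+d_\mu$. If $t<\delta'$, Theorem \ref{known},(2) shows that the second monomial is also the highest one. In this case every non-zero submodule contains the product $v$ of the highest weight vectors. Applying $\dagger$, we see that $v$ generates the module if $t>-\delta'$.

If $\ell_\mu\geq\ell_\nu$, we apply this to $W_\nu(z)\otimes W_\mu$, and otherwise to $W_\mu\otimes W_\nu(z)$. Simplicity follows. We also find that for $t>-\delta$, either $v$ generates the source of $\check R_{\nu\mu}(z)$, or $Pv$ lies in every non-zero submodule of the target. Either property excludes a pole, because the leading coefficient at a pole is a non-zero homomorphism vanishing in the highest weight.
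\end{proof}

\subsection{Complementary series}

\begin{thm}\label{unitary}
Every $W_\nu$ is unitary. For $z\in\A_\nu$, the operator $\check R_{\nu\nu}(|z|^2)$ on $W_\nu\otimes W_\nu$ is positive definite.
\end{thm}

\begin{proof}
We use induction on $m$, starting from Lemma \ref{fund}. Suppose that $W_\nu$ is unitary, and let $E_z=W_\nu(z)\otimes W_\nu(1/\bar z)$. Then $\check R_{\nu\nu}(|z|^2)$ maps $E_z$ to $W_\nu(1/\bar z)\otimes W_\nu(z)=E_z^\dagger$. So it defines an invariant sesquilinear form on $E_z$, equal to $1$ on the highest weight vector. For $z\in\A_\nu$ the module $E_z$ is simple, so this form is non-degenerate and Hermitian. Since $\check R_{\nu\nu}(1)=1$, it is positive definite for all $z\in\A_\nu$.

The form is regular at $z=q_\nu$, and positive semi-definite there. The quotient of $E_{q_\nu}$ by the radical is unitary and contains the highest weight. Hence the composition factor of highest weight is unitary. By Proposition \ref{poles}, this factor is $W_{\nu^-}\otimes W_{\nu^+}$. The module $W_{\nu^+}\simeq W_{\nu^+}^\dagger$ has an invariant Hermitian form, and the invariant form on a simple module is unique up to a scalar. So $W_{\nu^+}$ is unitary.
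\end{proof}

From now on $\dagger$ also denotes the adjoint of an operator. The adjoint of $\check R_{\nu\mu}(z)$ is a normalized homomorphism $W_\mu\otimes W_\nu(1/\bar z)\to W_\nu(1/\bar z)\otimes W_\mu$. Therefore
\begin{equation}\label{adj}
R_{\nu\mu}(z)^\dagger=R_{\nu\mu}(1/\bar z)^{-1}.
\end{equation}
In particular, $R_{\nu\mu}$ is unitary on $\T$, and $I_1$ is Hermitian.

\subsection{Some consequences}\label{conseq}

\begin{cor}\label{normal}
The operators $\bt_\nu(z)$ are normal. If $(Q_j)$ are Baxter polynomials for a joint eigenvector, then so are $Q_j^\dagger(z)=z^{n_j}\ol{Q_j(1/\bar z)}$.
\end{cor}

\begin{proof}
By \eqref{adj}, $\bt_\nu(1/\bar z)^\dagger=\Tr_{W_\nu}(R^{(1)}_{\nu o}(z)\cdots R_{\nu o}^{(L)}(z))^{-1}$. The antipode applied to the first factor of $\cR$ gives $\cR^{-1}$. So this operator is the transfer-matrix of the dual of $W_\nu(z)$, normalized by its lowest monomial, which is the inverse of the highest monomial of $W_\nu(z)$. It therefore commutes with all $\bt_\mu$.

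Now write \eqref{TQ} for the dual of $W_{i,1}(z)$, using Theorem \ref{known},(3), and take complex conjugates. Since $\ol{b_r(1/\bar z)}=b_r(z)^{-1}$, we obtain \eqref{TQ} with $\sy_j(z)$ replaced by $1/\ol{\sy_j(1/\bar z)}$. This is the function attached to $Q_j^\dagger$.
\end{proof}

\begin{cor}\label{inversion}
For all $L$, all joint eigenvalues and all $z\in\A_\nu$, we have
$$
|t_\nu(z)\,t_\nu(1/\bar z)|\leq(\dim W_\nu)^2.
$$
\end{cor}

\begin{proof}
Consider $U=R_{13}(z)R_{23}(1/\bar z)$ on $W_\nu\otimes W_\nu\otimes V$, and let $J=\check R_{\nu\nu}(|z|^2)\otimes1$. By naturality and \eqref{adj}, $JU=R_{13}(1/\bar z)R_{23}(z)J=(U^\dagger)^{-1}J$. So $U$ is unitary for the inner product defined by $J$. Hence $\bt_\nu(z)\bt_\nu(1/\bar z)$ is the partial trace of a unitary operator over a space of dimension $(\dim W_\nu)^2$.
\end{proof}

\begin{cor}\label{uniform}
Fix $\mu$ and a compact subset of $\A_\mu$. On this subset the norms $\|R_{\mu\nu}(z)^{\pm1}\|$ are bounded uniformly in $\nu$.
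\end{cor}

\begin{proof}
Let $\nu=(i,m)$. By \eqref{quasi}, $R_{\mu\nu}(z)$ is induced on a subquotient by $\prod_{s\in\sS_m}R_{\mu,(i,1)}(zq_i^s)$. So its divisor of poles is bounded by the sum of $m$ translates of a fixed finite divisor. By Proposition \ref{poles}, only the points with $|z|\geq q^{\ell_\mu-\ell_\nu}$ matter, and their number is bounded independently of $m$. All poles satisfy $|z|>q_\mu^{-1}$, and there is none at $\infty$, by \eqref{adj}.

Since $R_{\mu\nu}$ is unitary on $\T$, the maximum principle bounds it in the unit disc. Outside the disc we apply the maximum principle after cancelling the poles by Blaschke factors. Each of these is bounded below on our compact set. The bound for the inverse follows from \eqref{adj}.
\end{proof}

\section{The thermodynamic Bethe Ansatz equations}\label{tba}

In this section we study \eqref{BT} and \eqref{TBA} without reference to the spin chain. We show that a solution of \eqref{TBA} is unique and solves the variational problem. We then reduce its existence to a boundary value problem for harmonic functions. A dominant $h$ is fixed throughout.

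\subsection{The kernels}

By \eqref{kernels}, $G_{\nu\mu}$ is a sum of at most $\min(m,n)$ Poisson kernels. Likewise, $K_{\nu\mu}=K_{\mu\nu}$ is $\delta_{\nu\mu}$ times the Dirac measure at $1$, plus a signed sum of $O(\min(m,n))$ Poisson kernels $zb_r'/b_r$ with $r\geq1$. So, apart from the Dirac measure, both kernels are continuous and of size $O(\min(m,n))$. In particular, the $\sigma_\nu$ are continuous for any string density.

Define operators $\sD$ and $\sC$ on families $f=(f_\nu)$ by their action on Fourier coefficients:
$$
\wh{(\sD f)}_\nu=2\cosh(d_\nu x)\wh f_\nu-\wh f_{\nu^-}-\wh f_{\nu^+},\qquad
\wh{(\sC f)}_\nu=2\cosh(d_\nu x)\wh f_\nu-\sum_{(\mu,s)\in\cN(\nu)}\cosh(sx)\wh f_\mu .
$$

\begin{lem}\label{DC}
We have $\sD G=1$ and $\sC G=K$. If $\sD f=0$ and $\wh f_{i,m}(k)=o(m)$ for all $i$ and $k$, then $f=0$.
\end{lem}

\begin{proof}
As a function of $\ell=\ell_\nu$, the quantity $g(\ell)=g_{\nu\mu}$ vanishes at $0$ and is a combination of $e^{\pm\ell x}$ on each side of $\ell_\mu$. The identities follow by substitution. For a neighbor $j$ with $d_j>d_i$, one uses $\sum_{s\in\sS_r}\cosh(sx)=\sinh(rx)/\sinh x$ and
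$$
\sinh(rx)\,g(dn+d)+\sinh((d-r)x)\,g(dn)=\sinh(dx)\,g(dn+r),
$$
which holds because $d$ divides $\ell_\mu$. Finally, a solution of $\sD f=0$ has $\wh f_{i,m}$ proportional to $\sinh(d_imx)/x$.
\end{proof}

Let $\cN'(\nu)$ be the multiset of pairs $(\mu,s)$ with $(\nu,s)\in\cN(\mu)$. Since $G$ and $K$ are symmetric, $\sD K$ is the transpose of $\sC$. So applying $\sD$ to \eqref{BT} gives
\begin{equation}\label{local}
2\cosh(d_\nu x)\,\wh\sigma_\nu=\delta_{\nu o}+\wh{\hole_{\nu^-}}+\wh{\hole_{\nu^+}}+\sum_{(\mu,s)\in\cN'(\nu)}\cosh(sx)\,\wh\rho_\mu .
\end{equation}
Here $|s|<d_\nu$. For such $s$, the multiplier $\cosh(sx)/\cosh(d_\nu x)$ is convolution with a strictly positive smooth function, given by the harmonic measure of $\A_\nu$.

\subsection{String densities}

\begin{lem}\label{mass}
Let $\rho_\nu\geq0$ and $\sum_\nu\int\rho_\nu<\infty$. Suppose that $\sum_\mu\wh K_{\nu\mu}(0)\int\rho_\mu\leq\theta\,\wh G_{\nu o}(0)$ for all $\nu$, where $\theta\geq0$. Then
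$$
\sum_\nu\int\rho_\nu\leq C_0\theta,\qquad\sum_\nu\ell_\nu\int\rho_\nu\leq C_0\ell_o\theta,
$$
where $C_0$ depends only on $\g$. For a string density these bounds hold with $\theta=1$, and $\la(\rho)$ is dominant.
\end{lem}

\begin{proof}
Let $p$ be a multiple of $d$, and put $N_j=d_j^{-1}\sum_n\min(p,d_jn)\int\rho_{j,n}$. The hypothesis for $\ell_\nu=p$ reads $\sum_j(\al_i,\al_j)N_j\leq\theta\delta_{ii_0}\min(p,\ell_o)$. The inverse of the matrix $((\al_i,\al_j))$ has positive entries. It remains to take $p=d$ and $p\to\infty$.
\end{proof}

\begin{lem}\label{density}
For any positive continuous functions $\eta_\nu$, there is a unique string density with $\hole_\nu=\eta_\nu\rho_\nu$. All its components are strictly positive.
\end{lem}

\begin{proof}
Substitute $\rho_\nu=\sigma_\nu/(1+\eta_\nu)$ and $\hole_\nu=\sigma_\nu-\rho_\nu$ in \eqref{local}. We obtain a fixed point equation for $\sigma$ with positive kernels. Iterate it, starting from $\sigma=0$. The iterates increase and have finitely many non-zero components. So they satisfy \eqref{local} at $x=0$ with $\leq$ in place of $=$. Multiplying by the non-negative matrix $\wh G(0)$, we get
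$$
\int\hole_\nu+\sum_\mu\wh K_{\nu\mu}(0)\int\rho_\mu\leq\wh G_{\nu o}(0).
$$
By Lemma \ref{mass}, the sums $\sum\ell_\nu\int\rho_\nu$ are bounded. Hence the $\int\hole_\nu$ are bounded, uniformly in $\nu$. The iterates thus converge to the smallest non-negative solution of \eqref{local}. It satisfies \eqref{BT}, by Lemma \ref{DC}. We have $\sigma_o>0$, and \eqref{local} carries positivity from $\mu$ to $\mu^\pm$ and to the labels in $\cN(\mu)$.

Let $\rho'$ be another string density with the same $\eta$. Then $\tau=\rho'-\rho\geq0$ by minimality, and $K*\tau=-\eta\tau\leq0$. Lemma \ref{mass} with $\theta=0$ gives $\tau=0$.
\end{proof}

\subsection{The variational principle}

A \emph{source} is a family $\ep=(\ep_\nu)$ of real continuous functions on $\T$ with $\|\ep\|:=\sup_\nu\sup_\T|\ep_\nu|<\infty$. We write $h_\nu=m\al_i(h)$ and
$$
\Phi_\ep(\rho)=S(\rho)-\sum_\nu\int\ep_\nu\rho_\nu+\la(\rho)(h),\qquad \cP(\ep)=\sup_\rho\Phi_\ep(\rho).
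$$

\begin{prop}\label{var}
Let $\eta$ be a solution of \eqref{TBA} with source $\ep$. Put $\cL_\nu=\log(1+\eta_\nu^{-1})$ and $f_\nu=\sum_\mu G_{\nu\mu}*\cL_\mu$.

(1) We have $\cP(\ep)=\la_V(h)+f_o(1)$. The supremum is attained at the density of Lemma \ref{density} and nowhere else. In particular, $\eta$ is unique.

(2) If $f'$ corresponds to a solution with source $\ep'$, then $|f_\nu-f'_\nu|\leq C_0\|\ep-\ep'\|$ for all $\nu$.
\end{prop}

\begin{proof}
For any string density,
$$
S(\rho)\leq\sum_\nu\int\bigl(\rho_\nu\log(1+\eta_\nu)+\hole_\nu\cL_\nu\bigr),
$$
with equality exactly when $\hole_\nu=\eta_\nu\rho_\nu$ for all $\nu$. Substitute \eqref{TBA} and \eqref{BT} on the right. The two double sums containing $K$ converge absolutely, because $\sum\ell_\nu\int\rho_\nu$ and $\sum\int\cL_\nu$ are finite. They cancel, leaving $\sum\int(\ep_\nu+h_\nu)\rho_\nu+f_o(1)$. This proves (1), since the maximizer determines $\eta$.

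By (1) and Lemma \ref{mass}, $|f_o(1)-f_o'(1)|\leq C_0\|\ep-\ep'\|$. The system \eqref{TBA} does not involve $o$ and commutes with rotations of $\T$, so (2) follows.
\end{proof}

\subsection{A boundary value problem}

We call a function $F$ \emph{even} if $F(1/\bar y)=F(y)$, and \emph{odd} if $F(1/\bar y)=-F(y)$.

\begin{defi}
A source $\ep$ is \emph{solvable} if there are even continuous functions $F_\nu$ on $\ol\A_\nu$, harmonic in $\A_\nu$, such that $\sup_\T|F_{i,m}|=o(m)$ and, for $y\in\T$,
\begin{equation}\label{bvp}
e^{2F_\nu(q_\nu y)}=e^{F_{\nu^-}(y)+F_{\nu^+}(y)}+\exp\Bigl(-\ep_\nu(y)-h_\nu+\sum_{(\mu,s)\in\cN(\nu)}F_\mu(q^sy)\Bigr).
\end{equation}
\end{defi}

\begin{prop}\label{solv}
(1) If $\ep$ is solvable, the ratios $\eta_\nu$ of the first to the second term on the right of \eqref{bvp} solve \eqref{TBA}, and $f_\nu=F_\nu|_\T$.

(2) The set of solvable sources is closed, and on it each $\eta_\nu$ depends continuously on $\ep$ in the uniform norm.
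\end{prop}

\begin{proof}
Put $f_\nu=F_\nu|_\T$. The Fourier coefficients of $F_\nu(q^sy)$ are $\cosh(sx)\wh f_\nu$. So \eqref{bvp} gives
$$
\cL=\sD f,\qquad\log(1+\eta_\nu)=\ep_\nu+h_\nu+(\sC f)_\nu.
$$
Since $\cL\geq0$, the sequence $m\mapsto\int f_{i,m}$ is concave. It is $o(m)$, so its increments tend to $0$, and $\sum_m\int\cL_{i,m}=\int f_{i,1}<\infty$. Hence the Fourier coefficients of $G*\cL$ are $o(m)$. Lemma \ref{DC} now gives $f=G*\cL$ and $\sC f=K*\cL$. This proves (1).

Consider a convergent sequence of solvable sources. By Proposition \ref{var},(2), the $f_\nu$ converge uniformly in $y$ and $\nu$. If $d_\nu=d$, all shifts $s$ in \eqref{bvp} vanish. So these $F_\nu$ converge uniformly on the boundary of $\A_\nu$, and hence on $\ol\A_\nu$. For the other $\nu$, non-zero shifts occur only with $d_\mu=d$, and the same conclusion follows. This proves (2).
\end{proof}

\section{Quantum transfer-matrices and the free energy}\label{qtm}

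We now solve \eqref{bvp} by means of representation theory, and in doing so compute the moments of the transfer-matrices. Theorem \ref{main1} is deduced in Section \ref{proof1}.

\subsection{Definition}

Fix a finite list of labels $\mu_1,\dots,\mu_N$ and points $z_k\in\A_{\mu_k}$. Put $X_k=W_{\mu_k}$, $X=X_1\otimes\cdots\otimes X_N$, and
\begin{equation}\label{elem}
\bt=\prod_k\bt_{\mu_k}(z_k),\qquad \ep^{\bt}_\nu(y)=-2\sum_k\log|B_{\mu_k\nu}(z_k/y)|.
\end{equation}
The family $\ep^\bt$ is a source. On $X\otimes W_\nu$ consider
$$
M_\nu(y)=R_{\mu_1\nu}(z_1/y)\cdots R_{\mu_N\nu}(z_N/y),
$$
and let $\wt M_\nu(y)$ be the same product with $1/\bar z_k$ in place of $z_k$. By Proposition \ref{poles}, both are holomorphic and invertible near $\ol\A_\nu$. The \emph{quantum transfer-matrix} is the operator
$$
\sE_\nu(y):Z\longmapsto\Tr_{W_\nu}\bigl(e^{h-m\omega_i(h)}\,M_\nu(y)\,(Z\otimes1)\,\wt M_\nu(y)^{-1}\bigr)
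$$
on $\End X$, where $h$ acts on $W_\nu$. For $y\in\T$ we have $\wt M_\nu(y)^{-1}=M_\nu(y)^\dagger$. Hence
\begin{equation}\label{kraus}
\sE_\nu(y)Z=\sum_{a,b}p_a\,M_{ab}\,Z\,M_{ab}^\dagger,\qquad 0<p_a\leq1,
\end{equation}
where the $M_{ab}\in\End X$ are the entries of $M_\nu(y)$ in an orthonormal weight basis of $W_\nu$. The number $\chi_\nu=\sum_ap_a$ lies between $1$ and $\dim W_\nu$. Expanding both sides in this basis, we find that
\begin{equation}\label{trace}
\Tr_{V^{\otimes L}}\bigl(e^h\,\bt\,\bt^\dagger\bigr)=e^{L\la_V(h)}\Tr_{\End X}\sE_o(1)^L.
\end{equation}

\begin{lem}\label{TE}
The operators $\sE_\nu(y)$ commute, and for $y\in\T$,
$$
\sE_\nu(yq_\nu)\,\sE_\nu(yq_\nu^{-1})=\sE_{\nu^-}(y)\,\sE_{\nu^+}(y)+e^{-\ep^\bt_\nu(y)-h_\nu}\prod_{(\mu,s)\in\cN(\nu)}\sE_\mu(yq^s).
$$
\end{lem}

\begin{proof}
With $\cR$ in place of $R$ and with the twist $e^h$, the definition makes sense for every module $W$ in place of $W_\nu$. It gives a series $\mathcal E_W$ in $y^{-1}$, which is additive in exact sequences. By \eqref{quasi}, $\mathcal E_{W\otimes W'}=\mathcal E_{W'}\mathcal E_W$. So these series commute and satisfy the $T$-system. By \eqref{pairing}, returning to our normalization multiplies the last term by
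$$
e^{-h_\nu}\prod_k\frac{B_{\mu_k\nu}(z_k/y)}{B_{\mu_k\nu}(1/(\bar z_ky))}.
$$
On $\T$ this equals $e^{-h_\nu-\ep^\bt_\nu(y)}$.
\end{proof}

\subsection{The Perron--Frobenius eigenvalue}

The next proof combines the Perron--Frobenius argument for positive maps \cite{EH} with the device used to solve the quantum inverse problem in \cite{MT}.

\begin{prop}\label{PF}
The operators $\sE_\nu(y)$ have a positive definite joint eigenvector. Its eigenvalues $\Lambda_\nu(y)$ are holomorphic near $\ol\A_\nu$. For $y\in\T$, the number $\Lambda_\nu(y)$ is the spectral radius of $\sE_\nu(y)$, and $\log(\Lambda_\nu(y)/\chi_\nu)$ is bounded uniformly in $\nu$.
\end{prop}

\begin{proof}
Among the real subspaces of Hermitian matrices which are stable under all $\sE_\nu(y)$, $y\in\T$, and contain a non-zero positive semi-definite matrix, choose a minimal one. By Brouwer's theorem, each of the operators has a positive semi-definite eigenvector in it. The corresponding eigenspace is stable, so it is the whole subspace. Hence there is a joint eigenvector $Z\geq0$.

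By \eqref{kraus}, the image $X'$ of $Z$ is stable under all $M_{ab}$. So $X'\otimes W_\nu$ is stable under $M_\nu(y)$ for $y\in\T$, and hence for $y\in\A_\nu$. Take $\nu=\mu_1$ and $y=z_1$. Then $M_\nu(y)=PU$, where $P$ exchanges $X_1$ and $W_\nu$, and $U$ is invertible and does not act on $X_1$. For $a\in\End W_\nu$ we have $\Tr_{W_\nu}(PUa)=U_1a_1$, where the subscript means that $W_\nu$ is replaced by $X_1$. So $X'$ is stable under $U_1^{\pm1}$ and under all $a_1$. Thus $X'=X_1\otimes X''$, and $X''$ has the same stability property for the list $\mu_2,\dots,\mu_N$. By induction, $X'=X$.

The eigenvalue of a positive map on a positive definite matrix is its spectral radius. By Corollary \ref{uniform}, $\sE_\nu(y)$ maps the identity to a matrix between $C^{-1}\chi_\nu$ and $C\chi_\nu$, with $C$ independent of $\nu$. This gives the last assertion.
\end{proof}

\begin{thm}\label{nozero}
The function $\Lambda_\nu$ has no zeros in $\ol\A_\nu$. The source $\ep^\bt$ is solvable, with $F_\nu=\log|\Lambda_\nu|$, and
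\begin{equation}\label{moments}
\limsup_{L\to\infty}\frac1L\log\Tr\bigl(e^h\,\bt\,\bt^\dagger\bigr)=\cP(\ep^\bt).
\end{equation}
\end{thm}

\begin{proof}
Since $\Lambda_\nu$ is real on $\T$, we have $\Lambda_\nu(1/\bar y)=\ol{\Lambda_\nu(y)}$. For $y\in\T$, Lemma \ref{TE} gives
$$
|\Lambda_\nu(q_\nu^{\pm1}y)|^2=\Lambda_{\nu^-}(y)\Lambda_{\nu^+}(y)+e^{-\ep^\bt_\nu(y)-h_\nu}\prod_{(\mu,s)\in\cN(\nu)}\Lambda_\mu(q^sy).
$$
The first term is positive. The second is non-negative, because $\cN(\nu)$ is stable under $s\mapsto-s$. So $\Lambda_\nu$ does not vanish on the boundary of $\A_\nu$.

Now let $(z_k)$ vary in the connected set $\prod_k\A_{\mu_k}$. On $\T$, the function $\Lambda_\nu$ depends continuously on $(z_k)$, being a spectral radius. Near $\ol\A_\nu$ it is bounded by $\|\sE_\nu\|$. By Vitali's theorem it depends continuously on $(z_k)$ there as well. So the number of its zeros in $\A_\nu$ is constant. When all $z_k\in\T$, we have $\wt M_\nu=M_\nu$. The identity matrix is then a joint eigenvector, and $\Lambda_\nu=\chi_\nu$. Hence there are no zeros.

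The displayed relation is now \eqref{bvp}. Also $\sup_\T|F_{i,m}|=O(\log(m+1))$, by Proposition \ref{PF} and the polynomial growth of $\dim W_{i,m}$. So $\ep^\bt$ is solvable. For any matrix $E$, the spectral radius is $\limsup|\Tr E^L|^{1/L}$. Thus \eqref{moments} follows from \eqref{trace} and Propositions \ref{var} and \ref{solv}.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}\label{proof1}

\begin{prop}\label{trotter}
The source $\ep$ of a local Hamiltonian $H$ is solvable. For $\bt$ as in \eqref{elem}, so is $\ep+\ep^\bt$, and
$$
\limsup_{L\to\infty}\frac1L\log\Tr\bigl(e^{-H+h}\,\bt\,\bt^\dagger\bigr)=\cP(\ep+\ep^\bt).
$$
\end{prop}

\begin{proof}
For any joint eigenvalue, the holomorphic function $t_o(z)\ol{t_o(1/\bar z)}$ equals $1$ at $z=1$. By Corollary \ref{inversion}, it is bounded by $(\dim V)^2$ on $\A_o$. So its modulus is at least $1/2$ on a disc $\mathbb D$ around $1$ which depends neither on $L$ nor on the eigenvalue. Together with the obvious bound $|t_o|\leq C^L$ near $1$, this gives $|\log|t_o||\leq C'L$ on $\mathbb D$. The eigenvalue of $H$ is $\partial_H\log|t_o|$.

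For a large integer $n$, form a list $\mathcal Z_n$ as follows. For each $k$ with $c_k\neq0$, take the $k$ points $e^w$ with $w^k=-(k-1)!\,c_k/(2n)$, each repeated $n$ times. Let $u$ be bounded and harmonic on $\mathbb D$, with $u(1)=0$. Summing its Taylor series in $w$ over the $k$th roots of unity, we obtain
$$
\Bigl|\partial_Hu+2\sum_{z\in\mathcal Z_n}u(z)\Bigr|\leq\frac{C''}{n}\sup_{\mathbb D}|u|.
$$
Let $\bt_{[n]}=\prod_{z\in\mathcal Z_n}\bt_o(z)$. Taking $u=\log|t_o|$, we find that the eigenvalues of $e^{-H}$ and $\bt_{[n]}\bt_{[n]}^\dagger$ agree up to a factor $e^{O(L/n)}$. Taking $u=\log|B_{o\nu}(\,\cdot\,/y)|$, we find that $\ep^{\bt_{[n]}}\to\ep$. Now apply Theorem \ref{nozero} to $\bt_{[n]}\bt$ and let $n\to\infty$, using Propositions \ref{var},(2) and \ref{solv},(2).
\end{proof}

Take $\bt=1$. The upper limit is then a limit, since $H-h$ is a translation invariant interaction of finite range \cite{Ru}. Theorem \ref{main1} follows from Propositions \ref{var} and \ref{solv} and Lemma \ref{density}. \qed

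\section{Roots of the Baxter polynomials}\label{roots}

Fix $H$ and a dominant $h$, and write $\rho$ for $\rho^*$. In Section \ref{pot} we study the potentials of the predicted strings. In Sections \ref{typ} and \ref{asym} we show that they give the asymptotics of the eigenvalues. In Section \ref{proof2} we pass to the roots.

\subsection{Potentials of strings}\label{pot}

Define
$$
v^*_\nu(z)=\sum_\mu\int_\T\log|B_{\nu\mu}(z/y)|\,\rho_\mu(y)\,dy,\qquad \xi_\nu=\sum_\mu G_{\nu\mu}*\rho_\mu .
$$
The function $v_\nu^*$ is continuous and odd on $\C^\times$, and harmonic in $\A_\nu$. Its derivative with respect to $\log|z|$ on $\T$, which we call the \emph{radial derivative}, is $\xi_\nu$. By Lemma \ref{DC},
\begin{equation}\label{charges}
\rho_\nu=(\sD\xi)_\nu,\qquad\hole_\nu=G_{\nu o}-(\sC\xi)_\nu .
\end{equation}
To a family of functions $(v_\nu)$ we attach three functions, corresponding to the terms of \eqref{Tt}:
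$$
\mathsf a_\nu=v_\nu(zq_\nu)+v_\nu(zq_\nu^{-1}),\quad
\mathsf b_\nu=v_{\nu^-}(z)+v_{\nu^+}(z),\quad
\mathsf c_\nu=\log|B_{\nu o}(z)|+\sum_{(\mu,s)\in\cN(\nu)}v_\mu(zq^s).
$$
For the family $v^*$ we have $\mathsf a^*_\nu=\mathsf b^*_\nu$. Put $\kappa_\nu=\mathsf c^*_\nu-\mathsf b^*_\nu$. Then $\kappa_\nu$ is odd, and $\kappa_{i,m}(z)=\sum_{s\in\sS_m}\kappa_{i,1}(zq_i^s)$. The function $\kappa_{i,1}(z)$ is the predicted exponential rate of the factor that $A_{i,z}^{-1}$ contributes to \eqref{TQ}.

\begin{lem}\label{negative}
We have $\kappa_\nu(z)<0$ if $0<|z|<1$ and $|z|\notin q^\Z$.
\end{lem}

\begin{proof}
Write $z=q^ty$ with $y\in\T$. Suppose first that $0<t<d_\nu$. For $0<r\leq d_\nu$, let
$$
\Gamma_r(t)=\frac{\sinh(\min(t,r)x)\,\cosh((d_\nu-\max(t,r))x)}{x\cosh(d_\nu x)}.
$$
These are the Fourier coefficients of the Green function of the annulus $0<t<d_\nu$, with the Dirichlet condition at $t=0$ and the Neumann condition at $t=d_\nu$. This Green function is positive. We claim that
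\begin{equation}\label{green}
-\frac2\hbar\,\wh\kappa_\nu(t)=\Gamma_{d_\nu}(t)\bigl(\delta_{\nu o}+\wh{\hole_{\nu^-}}+\wh{\hole_{\nu^+}}\bigr)+\sum_{(\mu,s)\in\cN'(\nu)}\Gamma_{d_\nu-|s|}(t)\,\wh\rho_\mu .
\end{equation}
Both sides vanish at $t=0$. By \eqref{charges} and \eqref{local}, both have derivative $2\wh\sigma_\nu$ there. It remains to compare their images under $x^2-\partial_t^2$ on $0<t<d_\nu$. This operator sends the Fourier coefficients of $-\hbar^{-1}\log|b_r|$ to the Dirac measure at $t=r$.

The only terms of $\kappa_\nu$ that are not harmonic in this range are the $v^*_{j,dm}$, where $d_i=d$ and $j$ is a neighbor with $d_j<d$. Such a term contains the potential of $\log|b_r|$ with density $\rho_{j,n}$ for each $r=|dm-n|+2l-1<d$, $l\geq1$. These are exactly the $r<d$ for which the two pairs $((j,n),\pm(d-r))$ belong to $\cN'(\nu)$, and $\cN'(\nu)$ has no other pairs with $s\neq0$. This proves \eqref{green}. So $\kappa_\nu<0$ for $0<t<d_\nu$.

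Suppressing $y$, we have
$$
\kappa_{i,m}(t)=\kappa_{i,1}(t+d_i(m-1))+\kappa_{i,m-1}(t-d_i).
$$
For $0<t<d_i$, the left side is negative and the last term is non-negative, by oddness. This proves the lemma for $\kappa_{i,1}$. The general case follows from the same identity by induction on $m$.
\end{proof}

\subsection{Typical eigenvectors}\label{typ}

For $z\in\A_\nu$, define
$$
\psi_\nu(z)=\tfrac12\bigl(\cP(\ep+\ep^{\bt_\nu(z)})-\cP(\ep)\bigr).
$$
This is a continuous function of $z$.

\begin{lem}\label{psi}
For $y\in\T$, we have $\psi_\nu(ry)\leq\xi_\nu(y)\log r+o(|\log r|)$ as $r\to1$.
\end{lem}

\begin{proof}
Let $\rho^r$ be the maximizer for the source $\ep+\ep^{\bt_\nu(ry)}$. Using it as a trial density for $\ep$, we get
$$
\psi_\nu(ry)\leq\sum_\mu\int\log|B_{\nu\mu}(ry/w)|\,\rho^r_\mu(w)\,dw=\log r\sum_\mu(G_{\nu\mu}*\rho^r_\mu)(y)+O(\log^2r).
$$
For each $\mu$, the functions $\rho^r_\mu$ are uniformly bounded. By Lemma \ref{mass}, the tails of the sums over $\mu$, here and in \eqref{BT}, are uniformly small. So every weak limit point of $\rho^r$ as $r\to1$ is a string density. By Proposition \ref{solv},(2), it has the ratios $\eta_\nu$ of $\rho$. By Lemma \ref{density}, it equals $\rho$.
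\end{proof}

For each $L$, draw an eigenvector from the Gibbs measure. Let $\la_L$ be its weight, and put $v_{\nu,L}=L^{-1}\log|t_\nu|$.

\begin{lem}\label{typical}
(1) Almost surely, $\limsup_Lv_{\nu,L}\leq\psi_\nu$ almost everywhere in $\A_\nu$, for all $\nu$.

(2) If $h$ is regular, then $\la(\rho)$ is regular dominant, and $\la_L/L\to\la(\rho)$ almost surely.
\end{lem}

\begin{proof}
By Proposition \ref{trotter} and Theorem \ref{main1}, the expectation of $|t_\nu(z)|^2$ is at most $e^{2L\psi_\nu(z)+o(L)}$. So for $\delta>0$, the event $v_{\nu,L}(z)>\psi_\nu(z)+\delta$ has exponentially small probability. The Borel--Cantelli lemma and Fubini's theorem give (1).

Let $p(h)=\lim L^{-1}\log\Tr e^{-H+h}$ for arbitrary real $h$. This function is convex. It is real analytic, by Araki's theorem on one-dimensional interactions of finite range \cite{Ar}. The variational formula holds near a regular dominant $h$, so $\la(\rho)$ is the gradient of $p$ at $h$. The exponential Chebyshev inequality and the Borel--Cantelli lemma now give $\la_L/L\to\la(\rho)$.

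By Lemma \ref{mass}, the convex function $p(h+t\al_i^\vee)$ is non-decreasing for small $|t|$. If its derivative vanished at $0$, it would be constant on an interval, and hence on $\R$. But it is unbounded. So $\la(\rho)$ is regular.
\end{proof}

\subsection{Asymptotics of the eigenvalues}\label{asym}

\begin{thm}\label{eigen}
Let $h$ be dominant. Almost surely, for all $\nu$, the functions $L^{-1}\log|t_\nu|$ converge to $v_\nu^*$ in $L^1_{\mathrm{loc}}$ on $0<|z|<q_\nu^{-1}$.
\end{thm}

We will repeatedly use an elementary observation. If a fixed finite number of terms add up to zero and each has an exponential rate as $L\to\infty$, then the largest rate occurs at least twice.

\begin{proof}
Fix a sequence of eigenvectors with the property in Lemma \ref{typical},(1). Away from the finitely many poles of $R_{\nu o}$, the functions $v_{\nu,L}$ are subharmonic and locally bounded above, uniformly in $L$. We apply the compactness theorem for subharmonic functions \cite[Theorem 4.1.9]{Ho}. Every subsequence has a further subsequence along which each $v_{\nu,L}$ either tends to $v_\nu\equiv-\infty$ locally uniformly, or converges to a subharmonic $v_\nu$ in $L^1_{\mathrm{loc}}$ and almost everywhere. In both cases $v_\nu\geq\limsup v_{\nu,L}$ at every point. We must show that $v_\nu=v^*_\nu$ on $0<|z|<q_\nu^{-1}$.

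By \eqref{Tt}, the maximum of $\mathsf a_\nu,\mathsf b_\nu,\mathsf c_\nu$ is attained at least twice almost everywhere. By Proposition \ref{poles}, these three functions are subharmonic near $\T$ (we allow the constant $-\infty$). An inequality between subharmonic functions that holds almost everywhere holds everywhere.

\smallskip
\emph{Step 1: a dichotomy.} By Corollary \ref{inversion}, the subharmonic function $v_\nu(z)+v_\nu(1/\bar z)$ is non-positive on $\A_\nu$. By the maximum principle, it is either identically zero or everywhere negative. In the first case we call $\nu$ \emph{good}. The label $o$ is good, because $|t_o(1)|=1$.

If $\nu$ is good, then $v_\nu$ is harmonic and odd in $\A_\nu$, and $v_\nu\leq\psi_\nu$. Applying Lemma \ref{psi} from both sides of $\T$, we see that its radial derivative is $\xi_\nu$. Hence $v_\nu=v_\nu^*$ in $\A_\nu$.

\smallskip
\emph{Step 2: all labels are good.} Let $\nu$ be good. If $\nu^\pm$ are good, then $\mathsf b_\nu=\mathsf b_\nu^*$ near $\T$, and this function is harmonic and vanishes on $\T$. Otherwise $\mathsf b_\nu<0$ on $\T$. By upper semicontinuity, it is then bounded above by a negative constant near $\T$. The same alternative holds for $\mathsf c_\nu$ and the labels in $\cN(\nu)$, because $\cN(\nu)$ is stable under $s\mapsto-s$.

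Since $\nu$ is good, upper semicontinuity gives $\mathsf a_\nu\geq0$ on $\T$. As $\mathsf a_\nu\leq\max(\mathsf b_\nu,\mathsf c_\nu)$, the functions $\mathsf b_\nu$ and $\mathsf c_\nu$ cannot both be negative on $\T$.

Suppose that $\mathsf b_\nu$ is negative on $\T$. Then $\mathsf a_\nu=\mathsf c_\nu=\mathsf c^*_\nu$ near $\T$. So $\mathsf a_\nu$ is harmonic there, and hence so are its two subharmonic summands. Thus $v_\nu$ is harmonic and odd in a neighborhood of $\ol\A_\nu$. It follows that the radial derivative of $\mathsf a_\nu$ has Fourier coefficients $2\cosh(d_\nu x)\wh\xi_\nu$. Comparing with $\mathsf c_\nu^*$, we obtain $(\sC\xi)_\nu=G_{\nu o}$. By \eqref{charges}, this means that $\hole_\nu=0$.

If instead $\mathsf c_\nu$ is negative on $\T$, the same argument gives $\mathsf a_\nu=\mathsf b^*_\nu$ near $\T$ and $\rho_\nu=0$. Both conclusions contradict Lemma \ref{density}. So $\nu^\pm$ and the labels in $\cN(\nu)$ are good. Therefore all labels are good.

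\smallskip
\emph{Step 3: extension to the disc.} Suppose that $0<r\leq1$ and that $v_\mu=v_\mu^*$ almost everywhere on $rq_\mu<|z|<q_\mu^{-1}$, for all $\mu$. We have proved this for $r=1$. For almost all $z$ with $rq<|z|<1$, we then have $\mathsf b_\nu=\mathsf b_\nu^*$, $\mathsf c_\nu=\mathsf c_\nu^*$, and $v_\nu(zq_\nu^{-1})=v^*_\nu(zq_\nu^{-1})$. By Lemma \ref{negative}, $\mathsf c_\nu<\mathsf b_\nu$. Hence $\mathsf a_\nu=\mathsf b_\nu=\mathsf a^*_\nu$, and so $v_\nu(zq_\nu)=v^*_\nu(zq_\nu)$. Thus we may replace $r$ by $rq$, and the theorem follows by induction.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}\label{proof2}

Let $h$ be regular, and put $\la=\la(\rho)$. Fix a sequence of eigenvectors with both properties of Lemma \ref{typical}. Let $\pi_j^*$ be the measure on the right side in Theorem \ref{main2}. Pass to a subsequence along which the measures $L^{-1}\sum_{Q_j(w)=0}\delta_w$ converge weakly to measures $\pi_j$ on $\pone$. We must show that $\pi_j=\pi_j^*$.

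The functions $L^{-1}\log|\sy_j|$ converge in $L^1_{\mathrm{loc}}(\C^\times)$ to
$$
u_j(z)=\int\log|b_{d_j}(z/w)|\,d\pi_j(w).
$$
The same integral with $\pi_j^*$ is $v^*_{j,1}$. We may assume that this convergence, and that of Theorem \ref{eigen}, holds outside a null set which is stable under $q^\Z$ and contains the circles $|z|\in q^\Z$. Outside this set, the term of \eqref{TQ} labeled by $\sm$ has an exponential rate $U_\sm(z)$. For $|z|<q_i^{-1}$,
\begin{equation}\label{trop}
v^*_{i,1}(z)\leq\max_\sm U_\sm(z),\quad\text{with equality if only one term attains the maximum.}
\end{equation}

\smallskip
\emph{Step 1: no roots accumulate at $0$.} Put $\la'=\la+2\sum_j\pi_j(\{0\})\al_j$. We have $b_{d_j}(0)=q_j$, $b_{d_j}(\infty)=q_j^{-1}$, and $\la=\la_V-\sum_j\pi_j(\pone)\al_j$. Hence $u_j(q^kz)\to\hbar(\omega_j,\la'-\la_V)$ in $L^1_{\mathrm{loc}}$ as $k\to\infty$. Choose a sequence of integers $k$ along which this holds almost everywhere. If $\sm$ has weight $\gamma$, then along this sequence
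$$
U_\sm(q^kz)\to\hbar(\gamma,\la')-\hbar(\omega_i,\la_V),\qquad v^*_{i,1}(q^kz)\to\hbar(\omega_i,\la)-\hbar(\omega_i,\la_V).
$$
Let $\la^+$ be the dominant element in the Weyl group orbit of $\la'$. The maximum of $(\gamma,\la')$ over the weights of $W_{i,1}$ is $(\omega_i,\la^+)$. If $(\al_i,\la^+)>0$, it is attained by only one monomial, by Theorem \ref{known},(3) and the Weyl group invariance of characters. So \eqref{trop} gives $\la^+-\la=\sum_ir_i\al_i$ with $r_i\geq0$ and $r_i(\al_i,\la^+)=0$. Therefore
$$
(\la^+-\la,\la^+-\la)=-\sum_ir_i(\al_i,\la)\leq0,
$$
and $\la^+=\la$. It follows that $\la'\leq\la$. Hence $\pi_j(\{0\})=0$ and $\la'=\la$.

\smallskip
\emph{Step 2: from $0$ to the unit circle.} By Theorem \ref{known},(3), there is an $l_0$ such that the non-highest monomials in \eqref{TQ} involve only the variables $Y_{j,zq^l}$ with $1\leq l\leq l_0$. Since $\la'=\la$ is regular dominant, the limits in Step 1 are largest for the highest monomial alone. Its rate is $u_i$. So for almost every $z$ there are arbitrarily large $k$ such that $u_j=v^*_{j,1}$ at the points $zq^{k+1},\dots,zq^{k+l_0}$, for all $j$.

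Suppose that $|z'|<q^{-1}$ and that these equalities hold at $z'q,\dots,z'q^{l_0}$. For a non-highest monomial $\sm=Y_{i,z'}\prod A^{-1}_{j,c}$, we then have
$$
U_\sm(z')=v^*_{i,1}(z')+\sum\kappa_{j,1}(c)<v^*_{i,1}(z'),
$$
by Lemma \ref{negative}, because all $|c|\leq q|z'|<1$. So \eqref{trop} forces $u_i(z')=v_{i,1}^*(z')$. By descending induction on $k$, we obtain $u_j=v_{j,1}^*$ almost everywhere on $0<|z|<q^{-1}$.

\smallskip
\emph{Step 3: conclusion.} Taking Laplacians, we find that $\pi_j-\pi_j^*$ takes the same value on $E$ and $q_j^2E$, for every Borel set $E\subset\{0<|w|\leq1\}$. Its value on $q_j^{2k}E$ tends to $0$ as $k\to\infty$. Together with Step 1, this shows that $\pi_j=\pi_j^*$ on the closed unit disc.

By Corollary \ref{normal}, the same argument applies to the polynomials $Q_j^\dagger$. Since $\pi^*_j$ is invariant under $w\mapsto1/\bar w$, we get $\pi_j=\pi_j^*$ outside the disc as well. \qed

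\section{Ground states and isotropic chains}\label{examples}

We conclude with two limits of Theorem \ref{main1}.

\subsection{Zero temperature}

\begin{cor}\label{ground}
Let $\g$ be simply-laced, and let $\mathbb I$ be the adjacency matrix of its Dynkin diagram. The largest eigenvalue of $I_1/L$ converges to
$$
\sum_{k\in\Z}\bigl((2\cosh x-\mathbb I)^{-1}\bigr)_{i_0i_0}\,\frac{e^{-m_0x}\sinh(m_0x)}{\sinh x},\qquad x=\hbar|k|.
$$
\end{cor}

\begin{proof}
Theorem \ref{main1} with $H=h=0$ gives $0\leq S(\rho)\leq\log\dim V$. Now take $H=\beta I_1$, $h=0$, and $\beta\to-\infty$. We find that the limit is the supremum of $\xi_o(1)$ over all string densities, where $\xi=G*\rho$. By \eqref{charges}, $\xi=\sC^{-1}(G_{\cdot\,o}-\hole)$. The operator $\sC^{-1}=\sum_{r\geq0}\mathbb I^r(2\cosh x)^{-r-1}$ has non-negative kernels. So $\xi_o(1)$ is at most the stated sum. Equality holds for $\wh\rho_{i,m}=\delta_{mm_0}((2\cosh x-\mathbb I)^{-1})_{ii_0}$, which has $\hole=0$.
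\end{proof}

\subsection{The limit $q\to1$ in type $A$}

Let $\g=\sw_n$ and $V=\C^n$. Then $\check R_{oo}(z)=\Pi_++\frac{z-q^2}{1-q^2z}\Pi_-$, where $\Pi_\pm$ are the projections onto the $q$-symmetric and $q$-antisymmetric tensors. So $\hbar\check R'_{oo}(1)\to(1-P)/2$ as $q\to1$. The limiting Hamiltonian is
$$
H_{\mathrm{iso}}=\frac12\sum_{k\in\Z/L\Z}(1-P_{k,k+1}).
$$
This is the Heisenberg chain for $n=2$, and the chain of Sutherland \cite{Su} in general.

\begin{cor}
Let $\beta\in\R$, let $h$ be dominant, and put $\mathsf s(u)=1/(4\cosh(\pi u/2))$. Consider the following equations for continuous functions of $u\in\R$, where $f_{0,m}=f_{n,m}=f_{i,0}=0$:
$$
f_{i,m}=\mathsf s*\log\Bigl(e^{f_{i,m-1}+f_{i,m+1}}+\exp\Bigl(f_{i-1,m}+f_{i+1,m}-m\al_i(h)-\frac{2\beta m\,\delta_{i1}}{u^2+m^2}\Bigr)\Bigr).
$$
They have a unique solution in bounded functions with $\sup|f_{i,m}|=o(\sqrt m)$, and
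$$
\lim_{L\to\infty}\frac1L\log\Tr e^{-\beta H_{\mathrm{iso}}+h}=\omega_1(h)+f_{1,1}(0).
$$
\end{cor}

\begin{proof}
For two solutions, the norms $D_{i,m}=\sup|f_{i,m}-f'_{i,m}|$ satisfy
$$
2D_{i,m}\leq\max(D_{i,m-1}+D_{i,m+1},\ D_{i-1,m}+D_{i+1,m}).
$$
The numbers $w_{i,m}=\sqrt m\sin(\pi i/n)$ satisfy the opposite strict inequality. The ratio $D_{i,m}/w_{i,m}$ attains its maximum, which must therefore be $0$. This proves uniqueness.

Now take $H=\beta\hbar I_1$ and write $y=e^{\sqrt{-1}\,\hbar u}$. The sources $\beta\hbar G_{o\nu}$ are uniformly bounded as $\hbar\to0$. They converge locally uniformly to $2\beta m\delta_{i1}/(u^2+m^2)$. The Fourier transform of $\mathsf s$ is $1/(2\cosh x)$, so \eqref{bvp} is the stated system with these sources. Comparison with the zero source in Proposition \ref{var},(2) gives $|f_\nu|\leq\log\dim W_\nu+C$, uniformly in $\hbar$. The equations then make each $f_\nu$ equicontinuous in $\hbar$. Every limit point is a solution, so $f_{1,1}(0)$ converges. Finally, $\|\hbar I_1-H_{\mathrm{iso}}\|/L\to0$ uniformly in $L$, so the free energy converges too.
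\end{proof}

For $n=2$ these are the equations of \cite{Tak}, written for the $T$-functions.

\begin{example}
In the same limit, $\hbar$ times the sum in Corollary \ref{ground} becomes an integral. So the largest eigenvalue of $H_{\mathrm{iso}}/L$ converges to
$$
\int_\R e^{-|x|}\frac{\sinh((n-1)x)}{\sinh(nx)}\,dx=\frac1n\Bigl(\frac{\Gamma'(1)}{\Gamma(1)}-\frac{\Gamma'(1/n)}{\Gamma(1/n)}\Bigr).
$$
This is the value predicted in \cite{Su}. For $n=2$ it is Hulth\'en's value $\log2$.
\end{example}

\end{document}
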